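\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bA}{\mathbf A}
\newcommand{\bN}{\mathbf N}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[Stability and instability of spherical melting]{Stability and instability of spherical melting for the Stefan problem with surface tension}
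\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the one-phase Stefan problem with the Gibbs--Thomson law, a ball of ice surrounded by water disappears with radius $(3\sigma(T-t))^{1/3}$. Had\v zi\'c and Rapha\"el asked whether this regime is stable without radial symmetry. We show that the answer depends on the dimension. In the plane it is stable: nearby crystals obey the same law and become round at the sharp rate $(T-t)^{1/15}$. In space it is nonlinearly unstable, because of a quadratic interaction of neutral modes. The proof combines an energy weighted by the size of the boundary flux, a projection onto a positive ground state, and a Hopf-type argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem formulation}
We study the last moments of a crystal that melts in a surrounding liquid in the presence of surface tension. The crystal occupies a compact set $K(t)\subset\R^d$, $d=2$ or $3$, with boundary $\Gamma(t)$. The temperature $u$ of the liquid solves
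\begin{subequations}\label{stefan}
\begin{alignat}{2}
u_t-\Delta_xu&=0&&\quad\text{in }\R^d\setminus K(t),\\
V&=\partial_\nu u&&\quad\text{on }\Gamma(t),\\
u&=-\sigma\kappa&&\quad\text{on }\Gamma(t).\label{GT}
\end{alignat}
\end{subequations}
Here $\nu$ is the unit normal pointing into the liquid, $V$ is the normal speed at which the crystal recedes, and $\kappa$ is the average of the principal curvatures, equal to $1/R$ on a ball of radius $R$. The constant $\sigma>0$ is the surface tension. The flux $\partial_\nu u$ is the \emph{Taylor coefficient} of the problem.

\textsc{Herraiz, Herrero \& Vel\'azquez} \cite{HHV} found that a radial crystal which shrinks monotonically and vanishes at time $T$ has radius
\begin{equation}\label{law}
R(t)=(1+o(1))\,\big(3\sigma(T-t)\big)^{1/3}\qquad\text{as }t\to T .
\end{equation}
By a \emph{radial melting solution} we mean a radial solution on $[0,T)$, smooth up to the boundary, such that $u,u_r,u_{rr}$ are bounded on compact time intervals, $\dot R\le0$ near $T$, and \eqref{law} holds. For $d=3$ there is an explicit one:
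\begin{equation}\label{explicit}
u=-\sigma/|x|,\qquad R(t)=\big(3\sigma(T-t)\big)^{1/3}.
\end{equation}
\textsc{Had\v zi\'c \& Rapha\"el} \cite[Comment 2 after Theorem 1.1]{HR} posed the stability of \eqref{law} outside the radial class as an open problem. It is the subject of this paper.

Measuring lengths in units of $\sigma$ and times in units of $\sigma^2$, we take $\sigma=1$ from now on.

\subsection{Notation}
Let $n=d-1$. The symbols $\nabla$ and $\Delta$ refer to the unit sphere $\Sn$, whose points are denoted by $\omega$. We set
\[
(f,g)_k=\int_{\Sn}f\,(1-\Delta)^kg,\qquad |f|_k^2=(f,f)_k ,
\]
and use $|\cdot|_k$ also for the $H^k(\Sn)$ norm of a tensor. Note that $|(f,g)_3|\le|f|_2|g|_4$. Since $n\le2$, the space $H^k$ is an algebra for $k\ge2$, and $H^3\subset C^1$.

The mean of $f$ is $\bar f$. The projection onto spherical harmonics of degree $\ell$ is $\Pi_\ell$, and $\Pi=1-\Pi_1$. We write
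\[
J=-1-\tfrac1n\Delta,\qquad\text{so that}\qquad J+2\ge\tfrac12(1-\Delta).
\]
For a symmetric tensor $M$ we put $\Delta_Mf=M^{ij}\nabla_j(M^{ik}\nabla_kf)$. If $f$ is defined on $[0,\infty)\times\Sn$, its trace on $\{0\}\times\Sn$ is $f_\Gamma$. Unless stated otherwise, the constants $C$, $c$ and those implicit in $\lesssim$ are absolute.

\subsection{Fixing the domain}

\subsubsection{Gauss map coordinates}
Our crystals are strictly convex, and we describe them by the support function $p(t,\omega)=\max_{x\in K(t)}x\cdot\omega$. The liquid is parametrized by
\[
x=\nabla p+(p+\zeta)\omega,\qquad \zeta>0,\ \omega\in\Sn,
\]
where $\zeta$ is the distance to the crystal. With $M=(\nabla^2p+(p+\zeta)I)^{-1}$ we have $\nabla_x=\omega\partial_\zeta+M\nabla$. For $U(t,\zeta,\omega)=u(t,x)$, problem \eqref{stefan} becomes
\begin{subequations}\label{fixed}
\begin{gather}
U_t+VU_\zeta+\nabla V\cdot M\nabla U=U_{\zeta\zeta}+(\tr M)U_\zeta+\Delta_MU,\\
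p_t=-V,\qquad V=(U_\zeta)_\Gamma,\qquad U_\Gamma=-\kappa[p],
\end{gather}
\end{subequations}
where $\kappa[p]=\frac1n\tr(\nabla^2p+pI)^{-1}$. A translation of the crystal changes only $\Pi_1p$, which does not enter the coefficients.

\subsubsection{States and solutions}
Let $\mathcal X$ be the Hilbert space with norm
\[
\|U\|_{\mathcal X}^2=\int_0^\infty\Big(|U|_3^2+|U_\zeta|_3^2+\frac{|U|_4^2}{(1+\zeta)^2}\Big)e^{-\zeta}\,d\zeta .
\]
The \emph{asphericity} of a crystal is $\fa(p)=|\Pi p/\bar p-1|_5$.

\begin{definition}
A \emph{state} is a pair $(p,U)\in H^5\times\mathcal X$ with $\bar p>0$, $U_\Gamma=-\kappa[p]$ and $\fa(p)<\delta_*$, where $\delta_*$ is a small absolute constant. A \emph{solution} is a continuous curve of states which satisfies \eqref{fixed} almost everywhere, and for which
\[
|V|_4^2+\int_0^\infty\Big(|U_t|_3^2+|U_{\zeta\zeta}|_3^2+\frac{|U_\zeta|_4^2}{(1+\zeta)^2}+\frac{|U|_5^2}{(1+\zeta)^4}\Big)e^{-\zeta}\,d\zeta
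\]
is integrable on compact time intervals.
\end{definition}

Radial melting solutions belong to this class. The following statement is proved in Appendix \ref{se:lwp}.

\begin{proposition}\label{pr:lwp}
Every state is the initial value of a unique maximal solution. On compact subintervals of its lifespan, the solutions with nearby data exist and depend continuously on the data. A solution on $[0,T)$, $T<\infty$, extends beyond $T$ if
\[
\inf\bar p>0,\qquad\sup\fa(p)<\delta_*,\qquad\int_0^T\big(|V|_4^2+|U_\Gamma|_4^2\big)\,dt<\infty .
\]
\end{proposition}

For $\bar p<1$ we measure the deviation of a state from the profile $-1/|x|$ by
\begin{equation}\label{dev}
\fd(p,U)=\fa(p)+\Big(\int_0^\infty\Big|\bar p^{\,2}U_\zeta(\bar p^{\,2}y,\cdot)-\frac1{(1+\bar py)^2}\Big|_3^2e^{-y}\,dy\Big)^{1/2}.
\end{equation}
This is a continuous function of the state. For an initial state $(p_0,U_0)$ we write $\lambda_0=\bar p_0$ and $\fd_0=\fd(p_0,U_0)$.

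Here is an example. If $h_0$ is smooth and small in $H^5$, and $\Pi_0h_0=\Pi_1h_0=0$, then
\begin{equation}\label{model}
p_0=\lambda_0(1+h_0),\qquad U_0=-\frac1{\lambda_0+\zeta}+\Big(\frac1{\lambda_0}-\kappa[p_0]\Big)e^{-\zeta/\lambda_0}
\end{equation}
is a state with $|h_0|_5\le\fd_0\le C|h_0|_5$.

\subsubsection{Main results}

\begin{theorem}[Stability in the plane]\label{th:2d}
Let $d=2$.

\emph{(i)} There is $\epsilon_0>0$ such that, if $\lambda_0+\fd_0\le\epsilon_0$, the solution exists until the crystal shrinks to a point $x_*$ at a finite time $T$. It satisfies $\fa(p(t))\lesssim\fd_0+\sqrt{\lambda_0}$ on $[0,T)$, and
\begin{equation}\label{rate}
\left|\frac{p(t,\omega)-x_*\cdot\omega}{(3(T-t))^{1/3}}-1\right|_5=O\big((T-t)^{1/15}\big)\qquad\text{as }t\to T.
\end{equation}
The exponent $1/15$ cannot be increased.

\emph{(ii)} Every radial melting solution is stable. More precisely, given $\eta>0$, its initial state has a neighborhood all of whose elements generate solutions that shrink to a point in finite time, satisfy $\fa(p(t))\le\eta$ until then, and obey \eqref{rate}.
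\end{theorem}

When $d=3$ we write $\Pi_2p_0=\lambda_0\,\omega\cdot Q_0\omega$, with $Q_0$ symmetric and trace-free. For a symmetric matrix $Q$ with eigenvalues $e_1\le e_2\le e_3$, let $\gap Q=e_2-e_1$. Thus $\gap Q_0=0$ only if the quadrupole part of the crystal vanishes or is that of a prolate spheroid.

\begin{theorem}[Instability in space]\label{th:3d}
Let $d=3$. There is $\delta_0>0$, and for every $\beta>0$ there is $\epsilon_0>0$, with the following property. If
\[
\lambda_0+\fd_0\le\epsilon_0\qquad\text{and}\qquad\gap Q_0\ge\beta\,\fd_0>0,
\]
then at some time $t_1$ in the lifespan of the solution, the Hausdorff distance from $K(t_1)$ to every ball is at least $\delta_0\operatorname{diam}K(t_1)$.

In particular, the solution \eqref{explicit}, started from any sufficiently small radius, is unstable under arbitrarily small perturbations of its initial state.
\end{theorem}

\begin{remark}
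Theorem \ref{th:3d} is a statement of Lyapunov instability: the uniform roundness in Theorem \ref{th:2d} fails in space. We do not determine what happens after $t_1$. In particular, we do not exclude that the exponent $1/3$ persists.
\end{remark}

\subsection{A brief history of prior results}
For the Stefan problem with the Gibbs--Thomson law, global weak solutions of the two-phase problem were obtained by \textsc{Luckhaus} \cite{Lu}. Local classical solutions were constructed by \textsc{Escher, Pr\"uss \& Simonett} \cite{EPS}, among others. The dynamics near equilibria were studied by \textsc{Had\v zi\'c \& Guo} \cite{HG} and by \textsc{Pr\"uss, Simonett \& Zacher} \cite{PSZ}.

Without surface tension, the radius of a melting ball behaves like $\sqrt{T-t}$ with slowly varying corrections. Radial melting was described by \textsc{Herrero \& Vel\'azquez} \cite{HV}, \textsc{Had\v zi\'c \& Rapha\"el} \cite{HR} and \textsc{Zhang} \cite{Zh}. Radial singularities were recently classified by \textsc{Kriventsov \& Weiss} \cite{KW}. For nonradial solutions, \textsc{Andreucci, Herrero \& Vel\'azquez} \cite{AHV} gave formal asymptotics, and \textsc{Fioravanti, Ros-Oton \& Torres-Latorre} \cite{FRT} proved upper and lower bounds on the extinction rate. These nonradial results use the reformulation as an obstacle problem, which is not available when $\sigma>0$.

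For $\sigma>0$, the closest earlier work is the radial analysis of \cite{HHV}. We know of no previous result on nonradial extinction for \eqref{stefan}. A stable self-similar collapse was found for a different model, that of evaporating drops, by \textsc{Fontelos, Hong \& Hwang} \cite{FHH}. Theorem \ref{th:3d} contrasts with mean curvature flow, under which convex hypersurfaces become round in every dimension \cite{GH,Hu}.

\subsection{Methodology and outline of the paper}
The strategy has parallels in the work of \textsc{Had\v zi\'c \& Shkoller} \cite{HS} on the stability of steady states for $\sigma=0$. They weight the energy by the Taylor coefficient, which decays in their setting. They determine its size from a positive ground state and Hopf-type inequalities. The time derivative of the weight then produces a term which the energy does not control, but which eventually has a favorable sign. We work in a regime where the Taylor coefficient blows up.

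\subsubsection*{The weighted energy}
For a crystal of size $\lambda$, the Taylor coefficient is close to $\lambda^{-2}$. The front outruns diffusion, and only a layer of width $\lambda^2$ influences its motion. We therefore use the weight $\lambda^{-2}e^{-\zeta/\lambda^2}$; compare the Gaussian weights of \cite{HR}. Its time derivative contains the unbounded factor $\zeta$. The resulting term is not controlled by the energy or the dissipation, but it has the good sign because $\lambda^{-2}$ increases. The energy estimate then shows that the flux is slaved to the shape.

\subsubsection*{Projection onto the ground state}
In this weighted space, the normal part of the heat operator has the constants as its Neumann ground state. Projecting onto it gives a slow equation on $\Sn$. On harmonics of degree $\ell\ge2$, the linear part of that equation has the eigenvalue
\begin{equation}\label{eigen}
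\frac{3n-\ell(\ell+n-1)}{n+\ell(\ell+n-1)} .
\end{equation}
For $\ell=2$ this equals $-1/5$ in the plane and $0$ in space. In space we compute the quadratic interaction of the neutral modes, as is done for the semilinear heat equation by \textsc{Filippas \& Kohn} \cite{FK}.

\subsubsection*{The Hopf-type argument}
The maximum principle gives a sharp upper bound for the flux of a radial melting solution. Hopf's lemma then forces that solution into the perturbative regime. The preceding time interval is handled by continuous dependence.

\subsubsection*{Plan of the paper}
Section \ref{se:boot} introduces the renormalized variables and the bootstrap assumption. Section \ref{se:energy} contains the energy estimates. Theorems \ref{th:2d} and \ref{th:3d} are proved in Sections \ref{se:2d} and \ref{se:3d}. Appendix \ref{se:lwp} treats the local theory.

\section{Bootstrap assumption and a priori bounds}\label{se:boot}

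\subsection{Renormalized variables}
Given a positive scale $\lambda(t)$, define $s$, $a$, $z$ by
\[
\frac{ds}{dt}=\lambda^{-3},\quad s(0)=0,\qquad\lambda_s=-a\lambda,\qquad\zeta=\lambda z,
\]
and write
\[
p=\lambda(1+h)+x_c\cdot\omega,\quad\Pi_1h=0,\qquad U=\lambda^{-1}w,\qquad V=\lambda^{-2}v .
\]
Put
\[
B=\nabla^2h+hI,\qquad N=((1+z)I+B)^{-1},\qquad\rho=\frac1{1+z},
\]
and note that $\frac1n\tr B=-Jh$. Then \eqref{fixed} reads
\begin{subequations}\label{ren}
\begin{gather}
w_s+aw+(v+az)w_z+\nabla v\cdot N\nabla w=\lambda\big(w_{zz}+(\tr N)w_z+\Delta_Nw\big),\label{renw}\\
h_s=a(1+h)-\Pi v,\qquad v=(w_z)_\Gamma,\qquad w_\Gamma=-\tfrac1n\tr N_\Gamma ,\label{renb}
\end{gather}
\end{subequations}
and the center moves according to $\partial_sx_c\cdot\omega=-\lambda\Pi_1v$. The operator $\nabla^2+I$ annihilates harmonics of degree one, so $\partial_sB=a(I+B)-(\nabla^2v+vI)$. Differentiating the last equation in \eqref{renb}, we obtain
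\begin{equation}\label{dyn}
\partial_sw_\Gamma+aw_\Gamma=-\tfrac1nN_\Gamma^2:(\nabla^2v+vI).
\end{equation}

We fix the scale by
\begin{equation}\label{mod}
\lambda(0)=\lambda_0,\qquad a=1+\alpha,\qquad\alpha=-4\bar h .
\end{equation}
Since $a=-\lambda^2\dot\lambda$ and $\bar h=\bar p/\lambda-1$, this is an ordinary differential equation for $\lambda(t)$. It damps the radial mode. It also makes $a$ positive without any pointwise information on $v$.

Finally, let
\[
w=-\rho+\phi,\qquad\psi=\phi_z,\qquad v=1+g,
\]
so that $g=\psi_\Gamma$. Equations \eqref{ren} become
\begin{gather}
\phi_s+az\psi+\psi-\lambda\psi_z+f=0,\label{phi}\\
h_s=ah+\alpha-\Pi g,\qquad\phi_\Gamma=1-\tfrac1n\tr(I+B)^{-1},\label{h}
\end{gather}
where
\begin{equation}\label{f}
\begin{aligned}
f&=a\phi+g\psi+(g-\alpha)\rho^2+\nabla g\cdot N\nabla\phi-\lambda\Delta_N\phi-\lambda\cR_0,\\
\cR_0&=(\tr N)\psi+\rho^2(\tr N-2\rho).
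\end{aligned}
\end{equation}
When $h$ and $\psi$ vanish, $\cR_0=(n-2)\rho^3$. To track this source term, we set $\iota=1$ if $d=2$ and $\iota=0$ if $d=3$.

\subsection{The weight}
Let $d\mu=\lambda^{-1}e^{-z/\lambda}dz$, a probability measure on $(0,\infty)$. We write
\[
\av F=\int_0^\infty F\,d\mu,\qquad(F,\tilde F)_\mu=\av{(F,\tilde F)_3},\qquad\|F\|_k^2=\av{|F|_k^2}.
\]
Integration by parts, together with $\partial_s(d\mu)=a(1-z/\lambda)\,d\mu$, gives
\begin{equation}\label{ibp}
\av{F-\lambda F_z}=F_\Gamma,\qquad\av{F_s+azF_z}=\partial_s\av F+2a\av{zF_z},\qquad\av{zF_z}=\av{(z/\lambda-1)F}.
\end{equation}
We also have the Hardy inequalities
\begin{equation}\label{hardy}
\|\rho^j(F-F_\Gamma)\|_k\le2\lambda\|\rho^jF_z\|_k,\qquad j=0,1 .
\end{equation}
Indeed, $m=\rho^{2j}e^{-z/\lambda}$ satisfies $m\le-\lambda m'$, and \eqref{hardy} follows from one integration by parts and the Cauchy--Schwarz inequality.

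\subsection{The energy and dissipation functions}
To first order, the speed $g$ will be given by $G=2J(J+2)^{-1}h$. We measure the deviation of the flux from this value by
\[
\chi=\psi-G,\qquad\gamma=\chi_\Gamma=g-G,
\]
and define
\begin{equation}\label{ED}
\E=\|\chi\|_3^2,\qquad\D=\|\chi\|_3^2+\lambda^2\|\chi_z\|_3^2+\lambda^2\|\rho\chi\|_4^2+|\gamma|_4^2 .
\end{equation}
The ground state component of the temperature is $\Phi=\av\phi$, and the slow variable is
\[
\Theta=2h-\Pi\Phi .
\]
Its stable part is $\Theta^\flat=\Theta$ if $d=2$, and $\Theta^\flat=(1-\Pi_2)\Theta$ if $d=3$. We abbreviate
\begin{gather*}
A=|h|_5,\qquad X=|\Theta|_3,\qquad S=|\Theta^\flat|_3,\\
Y=S^2+\lambda\E,\qquad P=\|\rho\phi\|_4+|\phi_\Gamma|_4 .
\end{gather*}

\subsection{The bootstrap assumption}
Let $\epsilon>0$ be a small absolute constant. We work on an interval of times $s\ge0$, starting at $s=0$, on which
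\begin{equation}\label{boot}
A+\sqrt\E+\lambda\le\epsilon .
\end{equation}
Then $\fa(p)\le2A\le2\epsilon<\delta_*$ and $\frac12\le a\le\frac32$, so that
\begin{equation}\label{lam}
\lambda_0e^{-3s/2}\le\lambda\le\lambda_0e^{-s/2}.
\end{equation}
The algebra property and the identity $N_z=-N^2$ yield, for each $z\ge0$,
\begin{equation}\label{coef}
\begin{gathered}
|N-\rho I|_3\lesssim A\rho^2,\qquad|N-N_\Gamma|_3\lesssim z\rho,\\
|(\Delta_N-\rho^2\Delta)F|_2\lesssim A\rho^2|F|_4,\qquad|(\partial_z\Delta_N)F|_2\lesssim\rho^2|F|_4 .
\end{gathered}
\end{equation}
In the last expression, $\partial_z$ acts on the coefficients only.

\begin{lemma}\label{lm:basic}
Under assumption \eqref{boot},
\begin{gather}
|g|_4+|G_s|_3\lesssim A+\sqrt\D,\qquad|\gamma|_3^2\lesssim\sqrt{\E\D},\label{b1}\\
\|\psi\|_3\lesssim A+\sqrt\E,\qquad\|\phi\|_3+|\Phi+\Theta|_5\lesssim A+\lambda\sqrt\E,\label{b2}\\
\big|\Theta-(J+2)h-\tfrac1n\Pi|B|^2\big|_3\lesssim A^3+\lambda(A+\sqrt\E),\label{b3}\\
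A\lesssim X+\lambda\sqrt\E,\qquad X\lesssim A+\lambda\sqrt\E,\qquad P\lesssim|\Theta|_4+\sqrt\D.\label{b4}
\end{gather}
\end{lemma}

\begin{proof}
The operator $2J(J+2)^{-1}$ is bounded on every $H^k$. Hence $|G|_5\lesssim A$ and $|G_s|_3\lesssim|h_s|_3$. With \eqref{h}, this gives the first bounds in \eqref{b1} and \eqref{b2}. The second bound in \eqref{b1} follows from the first identity in \eqref{ibp}, applied to $|\chi|_3^2$.

By \eqref{h} and \eqref{ibp},
\begin{equation}\label{Phi}
\phi_\Gamma=-Jh-\tfrac1n|B|^2+O_{H^3}(A^3),\qquad\Phi=\phi_\Gamma+\lambda\av\psi .
\end{equation}
This proves \eqref{b3}, and hence the first two bounds in \eqref{b4}. The rest of \eqref{b2} follows from \eqref{hardy} and the identity $\Phi+\Theta=2h+\Pi_1\Phi$.

Finally, $|\av\psi|_4\lesssim\|\rho\psi\|_4$ because $\av{\rho^{-2}}\lesssim1$. Therefore \eqref{hardy} and \eqref{Phi} give
\[
P\lesssim|\Phi|_4+\lambda\|\rho\psi\|_4\lesssim|\Theta|_4+A+\sqrt\D ,
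\]
and we conclude with the bound on $A$.
\end{proof}

At the initial time, $A+\|\psi\|_3=\fd_0$ by \eqref{dev}. Thus
\begin{equation}\label{init}
A(0)^2+X(0)^2+\E(0)+Y(0)\lesssim\fd_0^2,
\end{equation}
and \eqref{boot} holds strictly at $s=0$ when $\lambda_0+\fd_0$ is small.

\section{Energy identity and the energy estimates}\label{se:energy}

Assumption \eqref{boot} is in force throughout this section. Primes denote derivatives in $s$.

\subsection{The energy identity}

\begin{proposition}\label{pr:id}
For almost every $s$,
\begin{equation}\label{id}
\frac\lambda2\E'+a\av{z|\chi|_3^2}+\lambda^2\|\chi_z\|_3^2+(\mathcal B,\gamma)_3=-\lambda\,(G_s+aG+f_z,\chi)_\mu ,
\end{equation}
where
\begin{equation}\label{calB}
\mathcal B=v^2-\tfrac1nN_\Gamma^2:(\nabla^2v+vI)+\nabla g\cdot N_\Gamma\nabla\phi_\Gamma-\lambda(\Delta_N\phi+\cR_0)_\Gamma .
\end{equation}
\end{proposition}

\begin{proof}
We pair \eqref{phi} with $\chi-\lambda\chi_z$. By the first identity in \eqref{ibp},
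\begin{equation}\label{test}
(F,\chi-\lambda\chi_z)_\mu=(F_\Gamma,\gamma)_3+\lambda(F_z,\chi)_\mu .
\end{equation}
Since $\psi_z=\chi_z$, the choice $F=\psi$ shows that
\[
(\psi-\lambda\psi_z,\chi-\lambda\chi_z)_\mu=(g,\gamma)_3+\lambda^2\|\chi_z\|_3^2 .
\]
Next take $F=\phi_s+az\psi$, so that $F_z=\chi_s+az\chi_z+G_s+a\psi$. The last two identities in \eqref{ibp} give $(\chi_s+az\chi_z,\chi)_\mu=\frac12\E'+a\av{(z/\lambda-1)|\chi|_3^2}$. Hence
\[
(\phi_s+az\psi,\chi-\lambda\chi_z)_\mu=(\partial_s\phi_\Gamma,\gamma)_3+\frac\lambda2\E'+a\av{z|\chi|_3^2}+\lambda(G_s+aG,\chi)_\mu .
\]
This formula does not use the equation. It is justified by mollifying $U$ in time at fixed $(\zeta,\omega)$, with $\lambda$ and $G$ unchanged. The limit can be taken because $\partial_s\phi_\Gamma\in L^2_sH^2$ by \eqref{dyn}, $\gamma\in L^2_sH^4$, and $e^{-\zeta/\lambda^2}$ decays faster than the weight in $\mathcal X$.

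Applying \eqref{test} to $f$ as well, we obtain \eqref{id} with $\mathcal B=\partial_s\phi_\Gamma+g+f_\Gamma$. Formula \eqref{calB} follows from \eqref{dyn}, since $\phi_\Gamma=w_\Gamma+1$ and $a+2g+g^2-\alpha=v^2$.
\end{proof}

\begin{remark}
The term $a\av{z|\chi|_3^2}$ comes from the growth of the Taylor coefficient. It is the counterpart of the critical term in \cite{HS}, and we use only its sign.
\end{remark}

\subsection{The estimate for the flux}

\begin{proposition}\label{pr:fast}
We have
\begin{equation}\label{fast}
\lambda\E'+c\D\le C\big(X^4+\lambda^2|\Theta|_4^2+\iota\lambda^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Call a term \emph{admissible} if it is bounded by a constant multiple of
\[
\epsilon\D+\big(A^2+\lambda(\iota+A+P)\big)\sqrt\D .
\]

\emph{Step 1. The boundary term.}
We expand \eqref{calB}, using $N_\Gamma^2=I-2B+O_{H^3}(A^2)$. The terms without a factor $\lambda$ have no constant part. Their linear part is
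\[
2g+Jg-2Jh=(J+2)\gamma .
\]
The other terms are bounded in $H^2$ by a multiple of
\[
|g|_3^2+A^2+A|g|_4+\lambda\big(P+\iota+A+|g|_3\big).
\]
By \eqref{b1}, $|g|_3^2\lesssim A^2+\epsilon\sqrt\D$. Therefore $(\mathcal B,\gamma)_3\ge\frac12|\gamma|_4^2$, up to admissible terms.

\emph{Step 2. The interior terms.}
We split $G_s+aG+f_z=I_1+I_2-\lambda I_3$, where
\begin{align*}
I_1&=G_s+aG+a\psi-2(g-\alpha)\rho^3-\lambda\partial_z\cR_0,\\
I_2&=g\chi_z+\nabla g\cdot(N\nabla\psi-N^2\nabla\phi),\\
I_3&=\Delta_N\chi+\Delta_NG+(\partial_z\Delta_N)\phi .
\end{align*}
By Lemma \ref{lm:basic}, $\|I_1\|_3\lesssim\iota+A+\sqrt\D$, so $\lambda(I_1,\chi)_\mu$ is admissible.

For $I_2$ we use $|g|_4\sqrt\E\lesssim(A+\sqrt\D)\sqrt\E\lesssim\epsilon\sqrt\D$. This gives
\[
\lambda|(I_2,\chi)_\mu|\lesssim|g|_4\sqrt\E\;\lambda\big(\|\chi_z\|_3+\|\rho\psi\|_4+P\big)\lesssim\epsilon\sqrt\D\,\big(\sqrt\D+\lambda A+\lambda P\big),
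\]
which is admissible.

For $I_3$, the bounds \eqref{coef} give
\[
\lambda^2(I_3,\chi)_\mu\le-\lambda^2\|\rho\chi\|_4^2+\lambda^2\E+C\lambda^2\big(A\|\rho\chi\|_4+A+P\big)\|\rho\chi\|_4 .
\]
All terms on the right except the first are admissible.

\emph{Step 3. Conclusion.}
Since $a>0$, we may discard $a\av{z|\chi|_3^2}$ from \eqref{id}. It follows that
\[
\frac\lambda2\E'+\lambda^2\|\chi_z\|_3^2+\lambda^2\|\rho\chi\|_4^2+\frac12|\gamma|_4^2
\]
is bounded above by admissible terms. By \eqref{hardy}, the last three summands control $\D$. We obtain \eqref{fast} from \eqref{b4} and Young's inequality.
\end{proof}

\subsection{The equation for the ground state component}
We average \eqref{phi} with respect to $\mu$. By \eqref{ibp},
\[
\Phi_s+2a\av{z\psi}+g+\av f=0 .
\]
The leading contribution of $g$ to this equation is $2g$. It cancels when we combine the equation with \eqref{h}, and this is the reason for the definition of $\Theta$. We find
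\begin{equation}\label{Theta}
\Theta_s=\alpha+a(4h-\Theta)+\Pi\Big[g\av\psi+\nabla g\cdot\av{N\nabla\phi}-\lambda\av{\Delta_N\phi}+\cR\Big],
\end{equation}
where $\cR=2a\av{z\psi}+(g-\alpha)\av{\rho^2-1}-\lambda\av{\cR_0}$. Since $\av{z^2}=2\lambda^2$,
\begin{equation}\label{R}
|\cR|_3\lesssim\lambda\big(\iota+A+\sqrt\D\big).
\end{equation}

Let $L$ be the operator equal to $-1$ on constants and to $4(J+2)^{-1}-1$ on harmonics of degree $\ell\ge2$. Its eigenvalues for $\ell\ge2$ are given by \eqref{eigen}. Consequently, in both dimensions,
\begin{equation}\label{gap}
(L\Theta^\flat,\Theta^\flat)_3\le-\tfrac15S^2 .
\end{equation}
By \eqref{mod} and \eqref{b3},
\begin{equation}\label{lin}
|\alpha+a(4h-\Theta)-L\Theta|_3\lesssim A^2+\lambda(A+\sqrt\E).
\end{equation}

\begin{proposition}\label{pr:slow}
We have
\begin{equation}\label{slow}
(S^2)'+\tfrac25S^2+\lambda|\Theta|_4^2\le C\big(SX^2+\lambda X^2+\iota\lambda+\epsilon\D\big).
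\end{equation}
\end{proposition}

\begin{proof}
Let $b=N_\Gamma\nabla g$, so that $|b|_3\lesssim X+\sqrt\D$. From \eqref{coef}, the inequality $1-\rho^2\le2z\rho$, and the Cauchy--Schwarz inequality, we obtain
\[
|\av{N\nabla\phi}-N_\Gamma\nabla\Phi|_3\lesssim\lambda P,\qquad|\av{\Delta_N\phi}-\Delta\Phi|_2\lesssim(A+\lambda)P .
\]
We replace $\Phi$ by $-\Theta$, with an error controlled in $H^5$ by \eqref{b2}. Then \eqref{Theta}, \eqref{R}, \eqref{lin} and Lemma \ref{lm:basic} give
\[
\Theta_s=L\Theta+\lambda\Delta\Theta-\Pi(b\cdot\nabla\Theta)+\cR_1+\cR_2,
\]
with $|\cR_2|_2\lesssim\epsilon\lambda P$ and
\[
|\cR_1|_3\lesssim X^2+\lambda(\iota+X)+(X+\sqrt\E+\lambda)\sqrt\D+\lambda P(X+\sqrt\D).
\]

We pair this equation with $\Theta^\flat$ in $H^3$. The usual commutator estimate for transport operators \cite[\S3.6]{Ta} gives $|(b\cdot\nabla\Theta^\flat,\Theta^\flat)_3|\lesssim|b|_3S^2$. Since $\Theta-\Theta^\flat$ lies in a fixed finite-dimensional space, the whole transport term is bounded by $C(X+\sqrt\D)XS$.

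Next, $P\lesssim|\Theta^\flat|_4+X+\sqrt\D$ and $S\lesssim\epsilon$. The two terms containing $P$ therefore contribute at most
\[
C\epsilon\lambda\big(|\Theta^\flat|_4^2+X^2+\D\big).
\]
Finally, since $\E\le\D$,
\[
S(X+\sqrt\E+\lambda)\sqrt\D\lesssim SX^2+\lambda X^2+\epsilon\D .
\]
We conclude by \eqref{gap}, the identity $(\Delta\Theta^\flat,\Theta^\flat)_3=S^2-|\Theta^\flat|_4^2$, and the bound $|\Theta|_4^2\le|\Theta^\flat|_4^2+CX^2$.
\end{proof}

\subsection{The combined estimate}
Let $\lambda_0+\fd_0$ be small. We denote by $s_*\in(0,\infty]$ the supremum of the times up to which the solution exists and satisfies \eqref{boot}.

\begin{proposition}\label{pr:main}
On $[0,s_*)$ we have
\begin{gather}
Y'+\tfrac25Y+c\big(\D+\lambda|\Theta|_4^2\big)\le C\big(SX^2+X^4+\lambda X^2+\iota\lambda\big),\label{Y}\\
S^2+\E\le C\big(\fd_0^2+\lambda_0+\epsilon^3\big).\label{point}
\end{gather}
If $s_*<\infty$, the solution exists beyond $s_*$, and equality holds in \eqref{boot} at $s_*$.
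\end{proposition}

\begin{proof}
Add \eqref{fast} and \eqref{slow}, and use $(\lambda\E)'\le\lambda\E'$. For small $\epsilon$, the terms $C\epsilon\D$, $\frac25\lambda\E$ and $C\lambda^2|\Theta|_4^2$ can be absorbed. This proves \eqref{Y}.

Since $X\lesssim\epsilon$ and $\E\le\D$, inequality \eqref{fast} implies
\[
\E'\le-\frac c\lambda\big(\E-C_1\epsilon^4\big)+C\lambda\big(|\Theta|_4^2+1\big)
\]
for some $C_1$. Let $\Xi=(\E-C_1\epsilon^4)_++C_2Y$. If $C_2$ is large, the terms $\lambda|\Theta|_4^2$ in this inequality and in \eqref{Y} combine with a good sign. Hence $\Xi'+\frac25\Xi\le C(\epsilon^3+\lambda_0)$, and \eqref{point} follows from \eqref{init}.

Suppose that $s_*<\infty$. By \eqref{lam}, $\lambda$ is bounded below. By \eqref{Y}, $\D+|\Theta|_4^2$ is integrable on $[0,s_*)$. Then $|g|_4^2+P^2$ is integrable by Lemma \ref{lm:basic}, and Proposition \ref{pr:lwp} extends the solution. The last assertion follows by continuity.
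\end{proof}

\section{Nonlinear stability in the plane}\label{se:2d}

\subsection{Proof of Theorem \ref{th:2d}(i)}

\emph{Step 1. Existence for all $s\ge0$.}
When $d=2$ we have $X=S$, so $A\lesssim\sqrt Y$ by \eqref{b4}. By \eqref{point}, the left-hand side of \eqref{boot} is at most $C(\fd_0+\sqrt{\lambda_0}+\epsilon^{3/2})$. We fix $\epsilon$, and then $\epsilon_0$, so that this is less than $\epsilon/2$. Proposition \ref{pr:main} gives $s_*=\infty$.

\emph{Step 2. Decay.}
Let $Y_*=\fd_0^2+\lambda_0$. By \eqref{Y} and \eqref{lam},
\begin{equation}\label{Y2}
Y'+\tfrac25Y+c\D\le C\big(Y^{3/2}+\lambda_0e^{-s/2}\big).
\end{equation}
Since $Y\lesssim\epsilon^2$, we first obtain $Y\lesssim Y_*e^{-s/3}$. The right-hand side of \eqref{Y2} is then at most $CY_*e^{-s/2}$, and therefore
\begin{equation}\label{decay}
A(s)^2+Y(s)+\int_s^\infty\D\lesssim Y_*e^{-2s/5}.
\end{equation}
This contains the bound on $\fa(p)$.

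\emph{Step 3. The melting law.}
In this step, constants may depend on the solution. Since $a=1+O(e^{-s/5})$, the quantity $\lambda e^s$ has a positive limit. Hence $T=\int_0^\infty\lambda^3ds$ is finite. From $\frac d{dt}\lambda^3=-3a$ we find
\[
\lambda^3=3(T-t)\big(1+O(e^{-s/5})\big).
\]
In particular, $e^{-s/5}$ is comparable to $(T-t)^{1/15}$.

The center satisfies $|\partial_sx_c|\lesssim\lambda\sqrt\D$, because $\Pi_1v=\Pi_1\gamma$. By \eqref{decay} and the Cauchy--Schwarz inequality, it has a limit $x_*$, and $|x_c-x_*|=O(\lambda e^{-s/5})$. Together with \eqref{decay}, this proves \eqref{rate}.

\emph{Step 4. Sharpness.}
Let $\theta=\Pi_2\Theta$. We project \eqref{Theta} and estimate the bracket in $L^2$. With \eqref{R} and \eqref{lin}, this gives
\[
|\theta_s+\tfrac15\theta|_0\lesssim A^2+\D+\lambda .
\]
By \eqref{decay} and \eqref{lam}, $e^{s/5}\theta$ converges to a limit $\theta_\infty=\theta(0)+O(Y_*)$.

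Take the state \eqref{model} with $h_0=\delta(\omega_1^2-\omega_2^2)$ and $\lambda_0=\delta^2$. By \eqref{b3}, $\theta_\infty=5h_0+O(\delta^2)$, which is nonzero for small $\delta>0$. Using \eqref{b3} again, we see that $e^{s/5}\Pi_2h\to\theta_\infty/5$. The left-hand side of \eqref{rate} is then bounded below by a positive multiple of $(T-t)^{1/15}$ near $T$. \qed

\subsection{A Hopf-type lemma for radial solutions}

\begin{lemma}\label{lm:hopf}
For every radial melting solution there are times $t_k\to T$ at which $\fd(p,U)\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1. Bounds on the flux.}
The function $F=u_r$ satisfies
\[
F_t=F_{rr}+\frac nrF_r-\frac n{r^2}F\qquad\text{for }r>R(t).
\]
We differentiate $u(t,R(t))=-1/R(t)$, and use $\dot R=-F$ and the heat equation. This gives
\begin{equation}\label{robin}
F_r=F\big(F-R^{-2}-nR^{-1}\big)\qquad\text{at }r=R(t).
\end{equation}
Choose $t_0$ so that $\dot R\le0$ on $[t_0,T)$, and let $C_0=\sup|F(t_0,\cdot)|$. On the lateral boundary $F\ge0$. At a positive maximum located there, $F_r\le0$, and so $F\le R^{-2}+nR^{-1}$ by \eqref{robin}. Since $R$ is nonincreasing, the maximum principle for bounded solutions yields
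\begin{equation}\label{Fbound}
-C_0\le F(t,r)\le\max\{C_0,\;R(t)^{-2}+nR(t)^{-1}\},\qquad t_0\le t<T .
\end{equation}

\emph{Step 2. Rescaling.}
By \eqref{law} and the mean value theorem for $R^3$, there are $t_k\to T$ with $R_k^2F(t_k,R_k)\to1$, where $R_k=R(t_k)$. For $-1\le\tau\le0$ and $y\ge0$, set
\[
\Psi_k(\tau,y)=R_k^2\,F\big(t,R(t)+R_k^2y\big),\qquad t=t_k+R_k^4\tau .
\]
By \eqref{Fbound}, we have $-o(1)\le\Psi_k\le1+o(1)$ and $R(t)/R_k\to1$, uniformly on this set.

Thus $\Psi_k$ solves a heat equation with bounded lower-order coefficients and bounded Neumann data. The H\"older and Schauder estimates for such problems \cite{Li} give a subsequence that converges locally, up to $y=0$ and $\tau=0$, to a classical solution of
\[
\Psi_\tau+\Psi(\tau,0)\Psi_y=\Psi_{yy}\quad(y>0),\qquad\Psi_y=\Psi(\Psi-1)\quad(y=0),
\]
for $-1<\tau\le0$. It satisfies $0\le\Psi\le1$ and $\Psi(0,0)=1$. In particular, $\Psi_y(0,0)=0$.

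\emph{Step 3. Hopf's lemma.}
Suppose that $\Psi(0,\cdot)\not\equiv1$. By the strong maximum principle, $\Psi<1$ for all $y>0$ and all $\tau\le0$ near $0$. Hopf's lemma then gives $\Psi_y(0,0)<0$, a contradiction. Hence $\Psi_k(0,\cdot)\to1$ pointwise and boundedly. The integral in \eqref{dev} tends to zero by dominated convergence, and $\fa(p)=0$.
\end{pro
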